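# Order-one instability of Lipschitz boundary layers without forcing, uniformly in the slip length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Rayleigh-unstable profile $U\in W^{1,\infty}(\mathbb R_+)$ with $U'\in L^2$ generates an order-one instability of the corresponding boundary layer for the unforced two-dimensional Navier–Stokes equations. The constants are uniform over all Navier conditions compatible with a fixed bound on the wall shear. If $U(0)=0$, this covers the whole range from free slip to no slip. The perturbation has finite energy and may be exponentially small. Beyond the slip regime treated by Paddick, order-one instability was previously known only with an external force and an analyticity assumption on the profile.

## 1. Introduction

### 1.1 Known results

Consider the Navier–Stokes equations in $\{y>0\}$ with viscosity $\varepsilon$ and boundary conditions
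$$u_2=0,\qquad \partial_yu_1=a_\varepsilon u_1\qquad\text{on }y=0,$$
where $a_\varepsilon\in[0,\infty]$. The value $a_\varepsilon=\infty$ means no slip. The datum $U(y/\sqrt\varepsilon)e_1$ generates a shear boundary layer.

Suppose that $U$ is linearly unstable for the Euler equations. The table shows how large a perturbation of initial size $\varepsilon^N$ is known to become in $L^\infty$. We write $a_\varepsilon\simeq\varepsilon^{-\beta}$.

| Reference | Wall | Profile | Force | Amplitude |
|---|---|---|---|---|
| Grenier [G] | no slip | smooth | none | $\varepsilon^{1/4}$ |
| Paddick [P] | $\beta=1/2$ | smooth, nondegenerate maximal growth rate | none | $1$ |
| Quarisa–Rodrigo [QR1] | any $\beta$ | smooth, flat at the wall | none | $\varepsilon^{\min\{(\beta-1/2)_+,\,1/4\}}$ |
| Grenier–Nguyen [GN] | no slip | analytic, simple eigenvalue | $O(\varepsilon^N)$ | $1$ |
| Quarisa–Rodrigo [QR2] | $\beta>1/2$ | analytic for $y>0$, flat at the wall, simple eigenvalue | $O(\varepsilon^N)$ | $1$ |
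| Bian–Grenier [BG] | no slip | analytic | $O(\varepsilon^N)$ | $1$ |
| Bian–Grenier [BG] | no slip | smooth | $O(\varepsilon^N)$ | $\varepsilon^\vartheta$, any $\vartheta>0$ |

We obtain amplitude $1$ for all these boundary conditions, with no force, for Lipschitz profiles, and with no simplicity or nondegeneracy assumption.

### 1.2 The theorem

Divide $t,x,y$ by $\sqrt\varepsilon$, and put $\nu=\sqrt\varepsilon$ and $\kappa=\sqrt\varepsilon\,a_\varepsilon$. The equations become
$$\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \operatorname{div}u=0,\tag{1.1}$$
$$u_2=0,\qquad\partial_yu_1=\kappa u_1\qquad\text{on }y=0.\tag{1.2}$$
The domain $\Omega$ is either $\mathbb R\times\mathbb R_+$ or $\Omega_k=(\mathbb R/\tfrac{2\pi}{k}\mathbb Z)\times\mathbb R_+$.

Let $U$ be real-valued, with
$$U\in W^{1,\infty}(\mathbb R_+),\qquad U'\in L^2(\mathbb R_+).\tag{1.3}$$
We call $U$ *Rayleigh unstable* if there are $k\in\mathbb R\setminus\{0\}$, $s\in\mathbb C$ with $\operatorname{Re}s>0$, and $0\ne\psi\in H^1_0(\mathbb R_+)$ such that, in distributions,
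$$\big((s+ikU)\psi'-ikU'\psi\big)'=k^2(s+ikU)\psi.\tag{1.4}$$
This says that $e^{st+ikx}(\psi',-ik\psi)$ solves the Euler equations linearized at $Ue_1$. Let $\sigma_*$ be the supremum of $\operatorname{Re}s$ over all such modes. It is finite (§5.1).

Let $V(t,y)$ be the bounded solution of
$$V_t=\nu V_{yy},\qquad V_y(t,0)=\kappa V(t,0),\qquad V(0,\cdot)=U.$$
Then $Ve_1$ solves (1.1)–(1.2). By *the solution* with datum $Ue_1+v_0$ we mean the weak solution with $u-Ve_1\in L^\infty_tL^2\cap L^2_tH^1$ on bounded time intervals. It is unique by the usual two-dimensional energy argument.

**Theorem 1.** *Let $U$ satisfy (1.3) and be Rayleigh unstable. Let $M\ge\|U'\|_\infty$ and $0<\mu<\sigma_*$. There are positive constants $\tau_0,c_0,K,x_0,y_0,y_1$ and a nontrivial compact interval $J\subset(0,\infty)$, depending only on $U,M,\mu$, with the following property.*

*Let $\Omega$ be the half-plane, or $\Omega_k$ with $k\in J$. Let $\nu>0$, $\kappa\in[0,\infty]$ and $T$ satisfy*
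$$\kappa|U(0)|\le M,\qquad 1\le T\le\tau_0/\nu,\tag{1.5}$$
*with the convention $\infty\cdot0=0$. Then there is a real divergence-free field $v_0$ satisfying (1.2) and*
$$\|\partial^\alpha v_0\|_{L^2\cap L^\infty}\le K^{1+|\alpha|}e^{-\mu T}\qquad(\alpha\in\mathbb N^2),\tag{1.6}$$
*such that the solution $u$ of (1.1)–(1.2) with datum $Ue_1+v_0$ satisfies*
$$\|u(t)-V(t)e_1\|_{L^2\cap L^\infty}\le Ke^{-\mu(T-t)}\qquad(0\le t\le T),\tag{1.7}$$
$$\int_{y_0}^{y_1}|u_2(T,x,y)|\,dy\ge c_0\qquad(|x|\le x_0).\tag{1.8}$$

The first condition in (1.5) holds whenever $U$ satisfies the boundary condition. It holds for every $\kappa\in[0,\infty]$ if $U(0)=0$. Paddick's regime is that of a fixed finite $\kappa$.

The relation between the time and the size of the datum is optimal up to the value of $\mu$. Indeed, $|V_y|\le M$ by Lemma 3, so the energy inequality gives $\|u(T)-V(T)e_1\|_2\le e^{MT/2}\|v_0\|_2$. Hence (1.8) forces $\|v_0\|_2\ge ce^{-MT/2}$.

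To state the result in the original variables, introduce the Gevrey norms
$$\|w\|_{r,\rho}=\sum_\alpha\frac{\rho^{|\alpha|}}{(\alpha!)^r}\|\partial^\alpha w\|_{L^2\cap L^\infty},\qquad r\ge1,\ \rho>0.$$

**Corollary 2.** *Let $U,M,\mu$ be as above, and let the domain be $\mathbb R\times\mathbb R_+$ or $(\mathbb R/2\pi\mathbb Z)\times\mathbb R_+$. Suppose that $\sqrt\varepsilon\,a_\varepsilon|U(0)|\le M$. For small $\varepsilon$ there are solutions $u^\varepsilon$ of the unforced equations, with data $U(y/\sqrt\varepsilon)e_1+w^\varepsilon$, such that*
$$\|u_2^\varepsilon(t_\varepsilon)\|_{L^\infty(y\le y_1\sqrt\varepsilon)}\ge c_0/y_1.$$
*Any one of the following can be arranged.*

1. *Given $N$ and $m$: $\ \|w^\varepsilon\|_{H^m}\le\varepsilon^N$ and $t_\varepsilon=C_{N,m}\sqrt\varepsilon\log(1/\varepsilon)$.*
2. *Given $r>1$ and $\rho>0$: $\ \|w^\varepsilon\|_{r,\rho}\le\exp(-\varepsilon^{-1/(2r)})$ and $t_\varepsilon=C_{r,\rho}\,\varepsilon^{(r-1)/(2r)}$.*
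3. *Given $0<\rho\le\mu\tau_0/(3K)$: $\ \|w^\varepsilon\|_{1,\rho}\le Ce^{-K\rho/\sqrt\varepsilon}$ and $t_\varepsilon=3K\rho/\mu$.*

*Proof.* Apply Theorem 1 with $T=t_\varepsilon/\sqrt\varepsilon$. In the periodic case choose $k\in J\cap\sqrt\varepsilon\,\mathbb Z$. Scaling (1.6) gives
$$\|\partial^\alpha w^\varepsilon\|_{L^2\cap L^\infty}\le C(K/\sqrt\varepsilon)^{|\alpha|}e^{-\mu t_\varepsilon/\sqrt\varepsilon},$$
which yields 1. Since $\sum_nx^n/(n!)^r\le e^{rx^{1/r}}$ for $x\ge0$, we also have
$$\|w^\varepsilon\|_{r,\rho}\le C\exp\big(2r(K\rho/\sqrt\varepsilon)^{1/r}-\mu t_\varepsilon/\sqrt\varepsilon\big).$$
This yields 2 and 3. ∎

In a Prandtl expansion, the normal velocity in the layer is $O(\sqrt\varepsilon)$. So the expansion fails in vanishing time for perturbations that are small in any given nonanalytic Gevrey class. For analytic perturbations, the setting of [SC], it can fail after a time proportional to the radius of analyticity. This confirms, at order-one amplitude, the optimality of analytic regularity suggested in the introduction of [GMM]. It does not contradict convergence in $L^2$.

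### 1.3 Method

The obstruction in earlier work is a viscous sublayer of thickness $\sqrt\nu$, whose large gradient defeats energy estimates. As in [SC, GN], we control it by tangential analyticity. However, for a nonanalytic profile one cannot expect uniform tangential analyticity in Eulerian coordinates, because the term $u_2\partial_yu$ loses a normal derivative.

We remove this term by letting the horizontal coordinate lines move with the fluid outside the sublayer. Inside the sublayer the coordinates stay Eulerian and viscosity controls the term. We then use parabolic norms that are uniformly local at scale $\sqrt\nu$. They form an algebra uniformly in $\nu$, so an exact solution follows from a contraction.

Several ingredients have precedents.

- Semi-Lagrangian coordinates are classical for hydrostatic flows; see [B].
- Constantin, Kukavica and Vicol [CKV] showed that the Euler equations propagate one-directional analyticity in Lagrangian variables but not in Eulerian ones.
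- Our choice of unknown is a version of Alinhac's good unknown [A].
- The scalar reduction in §5.1 adapts Ukai's [U].
- The indefinite Lyapunov form in §5.3 starts from the classical construction in [DK].

## 2. Parameters and the shear flow

Increasing $\mu$ strengthens the theorem, so we assume $\sigma_*/2<\mu<\sigma_*$. Fix a solution $(k_0,s_0,\psi_0)$ of (1.4) with $\operatorname{Re}s_0>\mu$. By complex conjugation we may take $k_0>0$.

The unstable eigenvalues at a fixed wave number are isolated (§5.1). So we can fix $\lambda_0\in(\mu,\operatorname{Re}s_0)$ that is not the real part of an eigenvalue at $k_0$. Set
$$\theta=\frac{\lambda_0-\mu}{2k_0},\qquad\omega_j(k)=j\mu+\theta|k|\quad(j=1,2).$$
Then
$$\omega_2(k+k')\le\omega_1(k)+\omega_1(k'),\qquad\omega_2(k)>\sigma_*,\qquad\omega_1(k)\le\lambda_0\ \text{ if }|k|\le2k_0.\tag{2.1}$$
Call a pair $(k,\omega)$ *admissible* if $\omega_1(k)\le\omega\le\omega_2(k)$. In that case $\omega\simeq1+|k|$.

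All constants, including those in $\lesssim$ and $\simeq$, depend only on $U,M,\mu$. They do not depend on $\nu,\kappa,T,k$ or $\tau_0$. We assume (1.5), decrease $\tau_0\le1$ finitely many times, and write
$$\eta=\tau_0^{1/4}.$$
Note that (1.5) implies $\nu\le\tau_0$. From now on the vertical variable is usually called $z$.

**Lemma 3.** *We have*
$$|V_z|\le M,\qquad\|V_t\|_{L^2((0,T)\times\mathbb R_+)}\lesssim\sqrt\nu,\qquad\|V(t)-U\|_\infty\lesssim(\nu t)^{1/4}.$$

*Proof.* Subtract from $V$ a fixed mollification of $U$, cut off near $z=0$. This gives an $L^2$ heat problem whose datum is in the form domain of the Robin Laplacian. Hence the usual identity holds:
$$\frac2\nu\int_0^t\|V_t\|_2^2+\|V_z(t)\|_2^2+\kappa V(t,0)^2=\|U'\|_2^2+\kappa U(0)^2\lesssim1.$$
The boundary terms are absent if $\kappa=\infty$. This proves the second bound and gives $\|V(t)-U\|_2\lesssim\sqrt{\nu t}$. The third bound follows from $\|f\|_\infty^2\le2\|f\|_2\|f'\|_2$.

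If $0<\kappa\le\infty$, the functions $\pm M(z+1/\kappa)$ are stationary solutions satisfying the boundary condition, and they enclose $U$. By comparison they enclose $V$, so $|V_z(t,0)|\le M$. This inequality is trivial if $\kappa=0$. The maximum principle for $V_z$ gives the first bound. ∎

Fix a smooth probability density $\varrho$ supported in $(0,1)$, and put
$$W(z)=\int U(z+\nu^{1/4}r)\varrho(r)\,dr,\qquad R=V-W.$$
Then $W$ is bounded, $\|W'\|_\infty\le M$, and
$$\|W-U\|_\infty\lesssim\nu^{1/4},\qquad\|W''\|_\infty\lesssim\nu^{-1/4},\qquad\|W'''\|_\infty\lesssim\nu^{-1/2},\qquad\lim_{\nu\to0}\|W'-U'\|_2=0.\tag{2.2}$$

## 3. Function spaces

Write $Z=z/\sqrt\nu$, so that $\partial_Z=\sqrt\nu\,\partial_z$. Put $\Lambda_k=1+|k|+\nu k^2$. For a function $F(t,z)$ on $(0,T)\times\mathbb R_+$, define
$$\|F\|_\omega=\|e^{\omega(T-t)}F\|_{L^2(dt\,dz)},$$
$$\|F\|_{Y^\omega}=\|F\|_\omega+\sup_{Z_0\ge0}\Big(\int_0^T\!\!\int_{Z_0}^{Z_0+1}e^{2\omega(T-t)}|F|^2\,dZ\,dt\Big)^{1/2},$$
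$$\|F\|_{X_k^\omega}=\|F_t\|_{Y^\omega}+\Lambda_k\|F\|_{Y^\omega}+\|F_{ZZ}\|_{Y^\omega}.$$
The global part of the $Y^\omega$ norm uses $dz$, while the local part uses $dZ$. Interpolation on unit $Z$-intervals gives
$$\Lambda_k^{1/2}\|F_Z\|_{Y^\omega}\lesssim\|F\|_{X_k^\omega}.\tag{3.1}$$

For a function of $(t,x,z)$, write $f=\int\hat f(k)e^{ikx}\,dk$. In the periodic case $dk$ is counting measure on the dual lattice. For $j=1,2$, define Banach spaces by
$$\|f\|_{\mathcal X_j}=\Big\|\,\|\hat f(k)\|_{X_k^{\omega_j(k)}}\Big\|_{L^1\cap L^2(dk)},\qquad\|f\|_{\mathcal Y_j}=\Big\|\,\|\hat f(k)\|_{Y^{\omega_j(k)}}\Big\|_{L^1\cap L^2(dk)}.$$
The norms with index $2$ dominate those with index $1$.

A *cell* is a unit square $\mathcal C\subset[0,T]\times[0,\infty)$ in the variables $(t,Z)$, with measure $dt\,dZ$. For coefficients $f(t,z)$ independent of $x$, set
$$\|f\|_{\mathcal Y_0}=\sup_{\mathcal C}\|f\|_{L^2(\mathcal C)},\qquad\|f\|_{\mathcal X_0}=\|f\|_{\mathcal Y_0}+\|f_t\|_{\mathcal Y_0}+\|f_{ZZ}\|_{\mathcal Y_0}.$$
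We have $V_{ZZ}=V_t$ and $\|V_t\|_{L^2(dt\,dZ)}\lesssim\nu^{1/4}$. Therefore Lemma 3 and (2.2) give
$$\|V\|_{\mathcal X_0}+\|W\|_{\mathcal X_0}+\|W'\|_{\mathcal X_0}\lesssim1,\qquad\|R\|_{\mathcal X_0}+\|\nu W'''\|_{\mathcal Y_0}\lesssim\eta.\tag{3.2}$$
With $\nabla=(\partial_x,\partial_z)$, (3.1) shows that, for $j=0,1,2$,
$$\|f\|_{\mathcal X_j}\simeq\|f\|_{\mathcal Y_j}+\|f_t\|_{\mathcal Y_j}+\|f_x\|_{\mathcal Y_j}+\nu\|\nabla^2f\|_{\mathcal Y_j}.\tag{3.3}$$

We say that a linear estimate holds *mode by mode* if it holds for functions $F(t,z)e^{ikx}$ in the norms $X_k^\omega$ and $Y^\omega$, uniformly over admissible pairs.

Fix a smooth function $\chi=\chi(Z)$ with $\chi=0$ for $Z\le1/2$ and $\chi=1$ for $Z\ge1$.

**Lemma 4.** *Every $f\in\mathcal X_1$ is continuous, and*
$$\|f(t)\|_{L^2\cap L^\infty(\Omega)}\lesssim e^{-\mu(T-t)}\|f\|_{\mathcal X_1}.\tag{3.4}$$
*If $i,j\ge0$ and $1\le i+j\le2$, then*
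$$\|fg\|_{\mathcal Y_{i+j}}\lesssim\|f\|_{\mathcal X_i}\|g\|_{\mathcal Y_j},\tag{3.5}$$
$$\nu\|\nabla f\otimes\nabla g\|_{\mathcal Y_{i+j}}+\|fg\|_{\mathcal X_{i+j}}\lesssim\|f\|_{\mathcal X_i}\|g\|_{\mathcal X_j}.\tag{3.6}$$
*If moreover $i\ge1$, $\operatorname{div}v=0$ and $v_2|_{z=0}=0$, then*
$$\|(1-\chi)v_2\,g_z\|_{\mathcal Y_{i+j}}\lesssim\|v\|_{\mathcal X_i}\|g\|_{\mathcal X_j}.\tag{3.7}$$
*When one index is $0$, (3.5)–(3.7) hold mode by mode.*

*Proof.* Consider a weighted mode $F=e^{\omega(T-t)}\hat f(k)$. For a coefficient of index $0$, take $k=\omega=0$. Put
$$[F]_{\mathcal C}=\|F_t\|_{L^2(\mathcal C)}+\Lambda_k\|F\|_{L^2(\mathcal C)}+\|F_{ZZ}\|_{L^2(\mathcal C)}.$$
Differentiating the weight is harmless because $\omega\lesssim\Lambda_k$. On a unit square we have the embeddings
$$H^1_tL^2_Z\cap L^2_tH^2_Z\subset C_tH^1_Z,\qquad L^\infty_tL^2_Z\cap L^2_tH^1_Z\subset L^4.$$
Together with $\|F\|_4^2\le\|F\|_2\|F\|_\infty$, they give, on each cell,
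$$\|F\|_{L^\infty}+\|F_Z\|_{L^\infty_tL^2_Z}+\|F_Z\|_{L^4}+\sqrt\nu|k|\,\|F\|_{L^4}\lesssim[F]_{\mathcal C}.\tag{3.8}$$
Integrating in $k$ proves continuity and the $L^\infty$ part of (3.4). The $L^2$ part follows from $H^1_tL^2_z\subset C_tL^2_z$ on unit time intervals and Plancherel's theorem.

Let $G$ be a weighted mode of $g$, at frequency $k'$. By (3.8),
$$\|FG\|_{L^2(\mathcal C)}\lesssim[F]_{\mathcal C}\|G\|_{L^2(\mathcal C)},\qquad\big\|(\sqrt\nu kF,F_Z)\otimes(\sqrt\nu k'G,G_Z)\big\|_{L^2(\mathcal C)}\lesssim[F]_{\mathcal C}[G]_{\mathcal C}.$$

In (3.7) only the region $Z\le1$ matters. A weighted mode $(F_1,F_2)$ of $v$ satisfies
$$\nu^{-1/2}F_2=-ik\int_0^ZF_1\,dZ'.\tag{3.9}$$
Hence, on a cell adjacent to the wall,
$$\|F_2G_z\|_{L^2(\mathcal C)}\le\|\nu^{-1/2}F_2\|_{L^2_tL^\infty_Z}\|G_Z\|_{L^\infty_tL^2_Z}\lesssim|k|\,\|F_1\|_{L^2(\mathcal C)}[G]_{\mathcal C}\le[F_1]_{\mathcal C}[G]_{\mathcal C}.$$

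Since $T\ge1$, each strip $\{Z_0\le Z\le Z_0+1\}$, and also the whole region, can be covered by cells with bounded overlap. Square the cell estimates and sum them, taking the supremum over cells in one factor. If there is a factor of index $0$, take the supremum in that one. This proves the mode-by-mode statements.

When $i=j=1$, the first inequality in (2.1) bounds the weight at $k+k'$ by the product of the two weights. Young's inequality in $k$ then gives (3.5), (3.7) and the first half of (3.6). The second half of (3.6) follows from these estimates, (3.3) and the Leibniz rule. ∎

## 4. The change of variables

For $j=1,2$, let $\mathcal V_j$ be the closed subspace of real vector fields in $\mathcal X_j$ that are divergence free and satisfy (1.2) in the variables $(x,z)$. Put
$$D=\partial_t+W\partial_x.$$
For $v\in\mathcal V_1$, define the displacement $\xi$ by
$$D\xi=\chi v_2,\qquad\xi|_{t=0}=0.\tag{4.1}$$
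It depends linearly on $v$ and vanishes for $Z\le1/2$. The next lemma shows that $\nabla\xi$ is as regular as $v$.

**Lemma 5.** *We have $\|\xi\|_{\mathcal X_1}+\|\nabla\xi\|_{\mathcal X_1}\lesssim\|v\|_{\mathcal X_1}$, and the same bound holds mode by mode.*

*Proof.* Let $(k,\omega)$ be admissible. Suppose that $q_t+ikWq=F$ and $q(0)=0$. Since $W$ is real, $|q(t,z)|\le\int_0^t|F(t',z)|\,dt'$. Young's inequality in time gives
$$\omega\|q\|_{Y^\omega}\le\|F\|_{Y^\omega}.$$
Apply this bound also to the equations for $q_Z$ and $q_{ZZ}$. Their sources are
$$F_Z-ikW_Zq\qquad\text{and}\qquad F_{ZZ}-2ikW_Zq_Z-ikW_{ZZ}q.$$
The coefficients $W_Z$ and $W_{ZZ}$ are bounded, and $|k|\lesssim\omega\lesssim\Lambda_k$. Using the equation to bound $q_t$, we obtain
$$(1+|k|)\|q\|_{X_k^\omega}\lesssim\|F\|_{X_k^\omega}.\tag{4.2}$$
This controls $\xi$ and $\xi_x$.

Differentiate (4.1) in $z$, and use $\partial_zv_2=-ikv_1$ and (3.9). Each mode satisfies
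$$(\partial_t+ikW)\xi_z=-ik\Big(W'\xi+\chi v_1+\chi_Z\int_0^Zv_1\,dZ'\Big).$$
Since $\chi_Z$ is supported in $Z\le1$, the expression in parentheses has $X_k^\omega$ norm $\lesssim\|v\|_{X_k^\omega}$. Now apply (4.2). ∎

Assume from now on that $\|v\|_{\mathcal X_1}\le r_0$, where $r_0$ is a small constant. Set
$$h=1+\xi_z,\qquad\gamma=h^{-1}\nabla\xi,\qquad\Phi(t,x,z)=(t,x,z+\xi).$$
By Lemmas 4 and 5 we have $1/2\le h\le3/2$, and $\Phi$ is a $C^1$ diffeomorphism of $[0,T]\times\overline\Omega$. By (3.6), the series $h^{-1}-1=\sum_{n\ge1}(-\xi_z)^n$ converges in $\mathcal X_1$, and its sum is a Lipschitz function of $v$.

Write $\nabla^\perp\xi=(-\xi_z,\xi_x)$. Define
$$\ell=v+W'\xi\,e_1+R\nabla^\perp\xi,\qquad n=h^{-1}\ell_1\nabla^\perp\xi,\qquad g=\ell+n,$$
and define the velocity $u$ by
$$u\circ\Phi=\tilde u:=V(t,z)e_1+g.\tag{4.3}$$
We have $g_1=\ell_1/h$ and $g_2=v_2+(R+g_1)\xi_x$. Consequently,
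$$h\tilde u_1=V+v_1+(W\xi)_z,\qquad\tilde u_2-\xi_x\tilde u_1=v_2-W\xi_x.\tag{4.4}$$
It follows that
$$h\,(\operatorname{div}u)\circ\Phi=\partial_x(h\tilde u_1)+\partial_z(\tilde u_2-\xi_x\tilde u_1)=\operatorname{div}v=0.$$
Near the wall, and at $t=0$, the map $\Phi$ is the identity and $u=Ve_1+v$. So $u$ satisfies (1.2) and $u(0)=Ue_1+v(0)$.

We now transform the momentum equation. The material derivative becomes
$$\partial_t+\tilde u_1\partial_x+h^{-1}(\tilde u_2-\xi_x\tilde u_1-\xi_t)\partial_z.$$
By (4.1) and (4.4), this equals
$$D+(R+g_1)\partial_x+h^{-1}(1-\chi)v_2\,\partial_z.$$
The gradient becomes $\nabla-\gamma\partial_z$. The Laplacian therefore becomes $\Delta-\Gamma_\gamma+\Gamma'_\gamma$, where
$$\Gamma_\gamma F=2\gamma\cdot\nabla F_z+(\operatorname{div}\gamma)F_z,\qquad\Gamma'_\gamma F=|\gamma|^2F_{zz}+\tfrac12(|\gamma|^2)_zF_z.$$

Let $E=(\partial_tu+u\cdot\nabla u-\nu\Delta u)\circ\Phi$. Using $V_t=\nu V_{zz}$, we find $E=E^{\rm lin}+E^{\rm nl}$, where
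$$E^{\rm lin}=(D-\nu\Delta)\ell+R\ell_x+\big[(1-\chi)v_2V_z+\nu\Gamma_{\nabla\xi}V\big]e_1,$$
$$\begin{aligned}E^{\rm nl}={}&(D+R\partial_x-\nu\Delta)n+g_1g_x+(1-\chi)v_2\big[(h^{-1}-1)V_ze_1+h^{-1}g_z\big]\\&+\nu\big(\Gamma_{\gamma-\nabla\xi}V-\Gamma'_\gamma V\big)e_1+\nu(\Gamma_\gamma-\Gamma'_\gamma)g.\end{aligned}$$
By (4.1),
$$(D-\nu\Delta)(W'\xi)=\chi W'v_2-\nu\Gamma_{\nabla\xi}W-\nu W'''\xi.$$
Hence
$$E^{\rm lin}=(D-\nu\Delta)v+W'v_2e_1+\mathcal Rv,$$
where
$$\mathcal Rv=(D-\nu\Delta)(R\nabla^\perp\xi)+R\ell_x+\big[(1-\chi)v_2R_z+\nu\Gamma_{\nabla\xi}R-\nu W'''\xi\big]e_1.$$
The operator $\mathcal R$ is linear and acts on each Fourier mode separately.

The transpose of the spatial Jacobian of $\Phi$ sends $E$ to $E+E_2\nabla\xi$. Put $\mathcal N(v)=E^{\rm nl}+E_2\nabla\xi$. Then (1.1) takes the form
$$(D-\nu\Delta)v+W'v_2e_1+\mathcal Rv+\mathcal N(v)+\nabla\tilde p=0,\qquad\tilde p=p\circ\Phi.\tag{4.5}$$

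**Proposition 6.**

*(a) Mode by mode, $\|\mathcal Rv\|_{Y^\omega}\lesssim\eta\|v\|_{X_k^\omega}$.*

*(b) We have $\mathcal N(0)=0$. If $v,v'\in\mathcal V_1$ have norm at most $r_0$, then*
$$\|\mathcal N(v)-\mathcal N(v')\|_{\mathcal Y_2}\lesssim(\|v\|_{\mathcal X_1}+\|v'\|_{\mathcal X_1})\|v-v'\|_{\mathcal X_1}.$$

*(c) If such a $v$ solves (4.5), then $u$ is the solution of (1.1)–(1.2) with datum $Ue_1+v(0)$, and*
$$\|u(t)-V(t)e_1\|_{L^2\cap L^\infty}\lesssim e^{-\mu(T-t)}\|v\|_{\mathcal X_1}.$$

*Proof.* (a) By Lemmas 4 and 5, the $X_k^\omega$ norms of $\xi$, $\nabla\xi$ and $\ell$ are bounded by that of $v$. Each term of $\mathcal Rv$ contains one of the small coefficients in (3.2). The first term is estimated by (3.6) and (3.3). The term containing $1-\chi$ is estimated by (3.7). The others are estimated by (3.5) and (3.6).

(b) The quantities $\ell$, $g$, $\nabla\xi$, $\gamma$ and $h^{-1}-1$ are Lipschitz functions of $v$ with values in $\mathcal X_1$, and they vanish at $v=0$. Call a function of $v$ *quadratic* in a given space if it vanishes at $0$ and satisfies the estimate in (b) in that space. By (3.6), the quantities
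$$n,\qquad\gamma-\nabla\xi=(h^{-1}-1)\nabla\xi,\qquad|\gamma|^2$$
are quadratic in $\mathcal X_2$. Each term of $E^{\rm nl}$ is then quadratic in $\mathcal Y_2$:

- For $(D+R\partial_x-\nu\Delta)n$ and $g_1g_x$, use (3.3) and (3.5).
- For the terms containing $1-\chi$, use (3.7), followed by (3.5) for the factor $h^{-1}-1$.
- The remaining terms are sums of components of $\nu A\,\nabla^2B$ and $\nu\nabla A\otimes\nabla B$. Either $A$ is quadratic in $\mathcal X_2$ and $B=V\in\mathcal X_0$, or $A\in\{\gamma,|\gamma|^2\}$ and $B=g$. Use (3.3), (3.5) and (3.6).

In particular, $v\mapsto E$ is Lipschitz into $\mathcal Y_1$ and vanishes at $0$. By (3.5), $E_2\nabla\xi$ is also quadratic in $\mathcal Y_2$.

(c) The field $\tilde u$ is bounded. By Lemma 4, both $\tilde u_t$ and $\nabla\big((\nabla-\gamma\partial_z)\tilde u\big)$ are locally square integrable up to the boundary. Thus the chain rule used above is valid, and $u_t,\nabla^2u\in L^2_{\rm loc}([0,T]\times\overline\Omega)$. So $u$ solves (1.1) almost everywhere and satisfies (1.2).

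It remains to check that $u$ lies in the uniqueness class. We have
$$(u-Ve_1)\circ\Phi=g+(V-V\circ\Phi)e_1,\qquad|V-V\circ\Phi|\le M|\xi|.$$
With (3.4), this gives the stated bound. Next,
$$|\nabla(V-V\circ\Phi)|\le M|\nabla\xi|+|\xi|\int_0^1|V_{zz}(t,z+r\xi)|\,dr.$$
The right side is in $L^2_{t,x,z}$, because $\xi\in L^\infty_tL^2_xH^1_z$, $V_{zz}\in L^2_{t,z}$ and $1+r\xi_z\ge1/2$. Also $g\in L^2_tH^1$. Hence $u-Ve_1\in L^\infty_tL^2\cap L^2_tH^1$. ∎

## 5. The linear problem

### 5.1 Reduction to a scalar equation

On $L^2(\mathbb R_+)$, define
$$S_kf(z)=|k|\int_0^ze^{-|k|(z-z')}f(z')\,dz',\qquad S_k^*f(z)=|k|\int_z^\infty e^{-|k|(z'-z)}f(z')\,dz'.$$
Both operators vanish for $k=0$, and otherwise they are averages of translations. So they have norm at most $1$ on $L^2$, $L^\infty$ and $Y^\omega$. Moreover,
$$\|S_kf\|_\infty\le|k|^{1/2}\|f\|_2,\qquad(S_kf)'=|k|(f-S_kf).\tag{5.1}$$

Put
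$$\mathcal J_kf=\big(f-S_kf,\ -i\operatorname{sgn}(k)S_kf\big).$$
For $k\ne0$, the function $\psi=S_kf/|k|$ lies in $H^1_0$, and
$$\mathcal J_kf=(\psi',-ik\psi),\qquad f=\psi'+|k|\psi.$$
Thus $\mathcal J_k$ is an isometry from $L^2$ onto the divergence-free modes of frequency $k$ that are tangent to the wall. This is also true for $k=0$.

By (5.1) and (3.1), $\mathcal J_k$ is uniformly bounded on $X_k^\omega$. Its adjoint
$$\mathcal J_k^*F=F_1-S_k^*F_1+i\operatorname{sgn}(k)S_k^*F_2$$
is uniformly bounded on $Y^\omega$. By the Helmholtz decomposition, a field $F\in L^2(\Omega)$ is a gradient if $\mathcal J_k^*\hat F(k)=0$ for almost every $k$.

Let $f\in H^2$, $v=\mathcal J_kf$ and $\Delta_k=\partial_z^2-k^2$. We have $v_1(0)=f(0)$ and $v_1'(0)=f'(0)-|k|f(0)$. So (1.2) becomes
$$f'(0)=(\kappa+|k|)f(0),\tag{5.2}$$
which means $f(0)=0$ when $\kappa=\infty$. We claim that
$$\mathcal J_k^*\Delta_kv=\Delta_kf,\qquad\mathcal J_k^*(ikWv+W'v_2e_1)=-L_k[W]f,\tag{5.3}$$
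where
$$L_k[W]=-ikW+B_k[W],\qquad B_k[W]=i\operatorname{sgn}(k)(1-2S_k^*)W'S_k.$$

The first identity holds because $S_k^*$ commutes with $\partial_z$ and $\mathcal J_k^*\mathcal J_k=I$. The second is trivial for $k=0$. For $k\neq0$, the relation $(\partial_z-|k|)S_k^*=-|k|$ gives
$$(\partial_z-|k|)\mathcal J_k^*F=F_1'-ikF_2,$$
$$(\partial_z-|k|)\big[Wf-(1-2S_k^*)(W'\psi)\big]=(W\psi'-W'\psi)'-k^2W\psi.$$
Hence $\partial_z-|k|$ sends both sides of the second identity to $ik[(W\psi'-W'\psi)'-k^2W\psi]$. Since $\partial_z-|k|$ is injective on $L^2(\mathbb R_+)$, the identity follows.

The same computation is valid in distributions for $f\in L^2$, with $U$ in place of $W$. It shows that (1.4) is equivalent to $L_k[U]f=sf$.

We record three further facts.

- We have $\|B_k[U]\|\le3M$, and $-ikU$ is skew-adjoint. Hence $\sigma_*\le3M$.
- The operator $U'S_k$ is Hilbert–Schmidt, so $B_k[U]$ is compact. By the analytic Fredholm theorem, the spectrum of $L_k[U]$ in $\{\operatorname{Re}s>0\}$ consists of isolated eigenvalues of finite multiplicity.
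- For each $k_*\in\mathbb R$,
$$\|L_k[W]-L_{k_*}[U]\|_{L^2\to L^2}\to0\qquad\text{as }(k,\nu)\to(k_*,0).\tag{5.4}$$
This follows from (2.2), (5.1) and the norm continuity of $S_k$ for $k\ne0$. At $k_*=0$, use $\|W'S_k\|\le|k|^{1/2}\|W'\|_2$.

We now study the equation
$$f_t=L_k[W]f+\nu\Delta_kf+G\quad\text{with boundary condition (5.2).}\tag{5.5}$$
It is a bounded perturbation of the Robin heat equation. For $G\in L^2_{t,z}$ and a datum in the form domain, it has a unique solution in $H^1_tL^2_z\cap L^2_tH^2_z$. For fixed $\nu$ and $T$, all the norms of this solution used below are finite.

### 5.2 Uniformly local regularity

**Lemma 7.** *There is a constant $k_\infty$ such that, for admissible $(k,\omega)$, the solution of (5.5) with $f|_{t=0}=0$ satisfies*
$$\|f\|_{X_k^\omega}\lesssim\|G\|_{Y^\omega}+\mathbf 1_{|k|\le k_\infty}\|f\|_\omega.$$

*Proof.* Put $F=e^{\omega(T-t)}f$, $H=e^{\omega(T-t)}(G+B_k[W]f)$ and $a=\omega+\nu k^2$. Then $a\ge\mu$, $a\simeq\Lambda_k$, and
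$$F_t+(a+ikW)F-F_{ZZ}=H,\qquad F_Z=bF\ \text{ at }Z=0,$$
where $b=\sqrt\nu(\kappa+|k|)\in[0,\infty]$.

Let $\rho=1$ or $\rho=\exp(-\tfrac12\sqrt\mu\,|Z-Z_0|)$. Multiply the equation by $\rho^2\bar F$, integrate in $Z$, and take real parts. The boundary term has a favorable sign, and
$$\sqrt\mu\,\|\rho F_Z\|\|\rho F\|\le\tfrac12\|\rho F_Z\|^2+\tfrac a2\|\rho F\|^2.$$
Here the norms are those of $L^2(dZ)$. Therefore
$$\frac{d}{dt}\|\rho F\|^2+a\|\rho F\|^2+\|\rho F_Z\|^2\le2\|\rho H\|\|\rho F\|.$$
Integrating in time gives
$$a\|\rho F\|_{L^2_{t,Z}}+a^{1/2}\|\rho F_Z\|_{L^2_{t,Z}}\lesssim\|\rho H\|_{L^2_{t,Z}}.$$

Next multiply by $\rho^2\bar F_t$, which is justified by mollifying in time. Since $|kW|\lesssim a$,
$$\|\rho F_t\|^2+\frac12\frac d{dt}\Big(\|\rho F_Z\|^2+b\,|\rho F|^2\big|_{Z=0}\Big)\lesssim\|\rho F_t\|\big(\|\rho H\|+a\|\rho F\|+\|\rho F_Z\|\big).$$
The boundary term is absent if $b=\infty$. Integrating in time bounds $\rho F_t$ by $\rho H$ in $L^2_{t,Z}$. The equation then gives the same bound for $\rho F_{ZZ}$.

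The choice $\rho=1$ controls the global parts of the norms. For the exponential weight, summing a geometric series bounds $\|\rho H\|_{L^2_{t,Z}}$ by a constant times the supremum of the norms of $H$ over unit strips. This controls the local parts. Hence
$$\|f\|_{X_k^\omega}\lesssim\|G\|_{Y^\omega}+\|B_k[W]f\|_{Y^\omega}.$$

The last term is at most $3M\Lambda_k^{-1}\|f\|_{X_k^\omega}$. It can be absorbed for $|k|>k_\infty$, if $k_\infty$ is large. For $|k|\le k_\infty$, (5.1) shows that $B_k[W]$ maps $L^2_z$ boundedly into $L^2_z\cap L^\infty_z$. Thus $\|B_k[W]f\|_{Y^\omega}\lesssim\|f\|_\omega$. ∎

### 5.3 A Lyapunov form that survives viscosity

The form in the next lemma equals $-\|f\|_2^2$ up to a smooth term of finite rank. For this reason viscosity has a favorable sign, up to $O(\nu)$, for every value of $\kappa$.

**Lemma 8.** *Fix $k_*\in\mathbb R$ and $\lambda>0$ such that $L_{k_*}[U]$ has no eigenvalue with real part $\lambda$. There is a self-adjoint operator $P$, whose range lies in the span of finitely many real functions in $C_c^\infty(0,\infty)$, such that the form*
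$$q(f)=\langle Pf,f\rangle-\|f\|_2^2$$
*has the following properties.*

*(a) For $k$ near $k_*$, $\nu$ small and all $\kappa\in[0,\infty]$, every solution of (5.5) satisfies*
$$\frac d{dt}q(f)\ge2\lambda q(f)+\frac\lambda4\|f\|_2^2-C\|G\|_2^2.$$
*The neighborhood, the bound on $\nu$ and the constant $C$ depend only on $U,k_*,\lambda$.*

*(b) If $L_{k_*}[U]f=sf$ with $f\ne0$ and $\operatorname{Re}s>\lambda$, then $q(f)>0$.*

*(c) If there is no such eigenvalue, then $q\le0$.*

*Proof.* The bounded operator $A=L_{k_*}[U]-\lambda$ has no spectrum on the imaginary axis. Let $\Pi_+$ and $\Pi_-$ be its Riesz projections for the right and left half-planes. The projection $\Pi_+$ has finite rank. Define a self-adjoint operator $Q_0$ by
$$\langle Q_0f,f\rangle=2\lambda\int_0^\infty\Big(\|e^{-tA}\Pi_+f\|_2^2-\|e^{tA}\Pi_-f\|_2^2\Big)dt.$$
The corresponding operator integral converges in norm, and
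$$2\operatorname{Re}\langle Q_0Af,f\rangle=2\lambda\big(\|\Pi_+f\|_2^2+\|\Pi_-f\|_2^2\big)\ge\lambda\|f\|_2^2.$$

Modulo compact operators, $e^{tA}\Pi_-$ equals $e^{-\lambda t}e^{-ik_*tU}$, and $e^{-ik_*tU}$ is unitary. Since $2\lambda\int_0^\infty e^{-2\lambda t}dt=1$, the operator $Q_0+I$ is compact. If $\Pi_+=0$, then $Q_0\le-cI$, because $\|e^{tA}f\|_2\ge e^{-t\|A\|}\|f\|_2$.

Choose an orthonormal basis of $L^2$ consisting of real functions in $C_c^\infty(0,\infty)$. Let $\pi_m$ be the projection onto the span of its first $m$ elements. Set $P=\pi_m(Q_0+I)\pi_m$ and $Q=P-I$. Then $Q\to Q_0$ in norm as $m\to\infty$. For large $m$, property (c) holds and
$$2\operatorname{Re}\langle QAf,f\rangle\ge\tfrac34\lambda\|f\|_2^2.$$
Applying this inequality to an eigenfunction gives (b).

By (5.4), for $k$ near $k_*$ and $\nu$ small,
$$2\operatorname{Re}\langle QL_k[W]f,f\rangle\ge2\lambda q(f)+\tfrac\lambda2\|f\|_2^2.$$
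Condition (5.2) gives $\langle\Delta_kf,f\rangle\le0$. Since $Pf\in C_c^\infty(0,\infty)$,
$$\nu\operatorname{Re}\langle Q\Delta_kf,f\rangle\ge\nu\operatorname{Re}\langle f,\Delta_kPf\rangle\ge-C\nu\|f\|_2^2.$$
Young's inequality for the term $2\operatorname{Re}\langle QG,f\rangle$ completes the proof of (a). ∎

### 5.4 The inverse and the growing solutions

Define
$$\mathcal L_kf=f_t-L_k[W]f-\nu\Delta_kf+\mathcal J_k^*\mathcal R\mathcal J_kf.$$
By (5.3), this is $\mathcal J_k^*$ applied to the linear part of (4.5), with $v=\mathcal J_kf$.

**Proposition 9.** *If $\tau_0$ is small, then for every $k\in\mathbb R$ and $G\in Y^{\omega_2(k)}$ there is a unique solution of $\mathcal L_kf=G$ satisfying (5.2) and $f|_{t=0}=0$. It obeys*
$$\|f\|_{X_k^{\omega_2(k)}}\lesssim\|G\|_{Y^{\omega_2(k)}}.$$

*Proof.* First consider (5.5) with zero datum, and put $\omega=\omega_2(k)$. Apply Lemma 8 with $\lambda=2\mu>\sigma_*$ at each point of $[-k_\infty,k_\infty]$, and take a finite subcover. The resulting forms satisfy $q\le0$. Since $\omega\ge\lambda$, for $|k|\le k_\infty$ we get
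$$\frac d{dt}\big(e^{2\omega(T-t)}q(f)\big)\ge e^{2\omega(T-t)}\Big(\frac\lambda4\|f\|_2^2-C\|G\|_2^2\Big).$$
Integrate over $[0,T]$, using $q(f(0))=0$ and $q(f(T))\le0$. This gives $\|f\|_\omega\lesssim\|G\|_\omega$. Lemma 7 now gives the desired estimate for (5.5), for all $k$.

By Proposition 6(a), the operator $\mathcal J_k^*\mathcal R\mathcal J_k:X_k^\omega\to Y^\omega$ has norm $O(\eta)$. A Neumann series finishes the proof. ∎

For fixed $\nu,\kappa,T$, these solution operators depend measurably on $k$. Indeed, they are limits of iterations built from the Robin heat semigroup and the explicit operators above. They also respect the symmetry $(k,f)\mapsto(-k,\bar f)$.

We next choose the initial shape of the perturbation. From now on, $q$ and $P$ are those given by Lemma 8 for $(k_*,\lambda)=(k_0,\lambda_0)$. By part (b) of that lemma, $q(\psi_0'+k_0\psi_0)>0$.

Consider Schwartz functions $\phi$ on $\mathbb R$ that have compactly supported Fourier transform and satisfy
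$$\phi(0)=\phi'(0)=\phi''(0)=0.$$
Their restrictions are dense in $H_0^1(\mathbb R_+)$. To see this, approximate a function in $C_c^\infty(0,\infty)$ in $H^3(\mathbb R)$ by smooth frequency truncation. Then remove the three small values at $0$ by subtracting a combination of three fixed band-limited Schwartz functions.

We can therefore fix such a $\phi$, and a compact interval $J\subset[k_0/2,2k_0]$ with $k_0$ in its interior, such that Lemma 8(a) applies on $J$ and
$$f_k^0:=\phi'+k\phi\qquad\text{satisfies}\qquad q(f_k^0)\ge c>0\quad(k\in J).$$
The function $f_k^0$ satisfies (5.2) for every $\kappa$. Regard it as independent of time. Applying Proposition 9 to the difference $f_k-f_k^0$, we obtain a solution of
$$\mathcal L_kf_k=0,\qquad f_k|_{t=0}=f_k^0,$$
satisfying (5.2). Put $v^k=\mathcal J_kf_k$.

**Proposition 10.** *There are real functions $\varphi_1,\dots,\varphi_d\in C_c^\infty(0,\infty)$, depending only on $U$ and $\mu$, such that, for small $\tau_0$ and all $k\in J$,*
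$$e^{\lambda_0T}+\|v^k\|_{X_k^{\lambda_0}}\lesssim\max_{1\le j\le d}\Big|\int_0^\infty v_2^k(T,z)\varphi_j(z)\,dz\Big|.$$

*Proof.* The pair $(k,\lambda_0)$ is admissible by (2.1). The function $f_k$ solves (5.5) with $G=-\mathcal J_k^*\mathcal Rv^k$, and
$$\|G\|_{Y^{\lambda_0}}\lesssim\eta\|f_k\|_{X_k^{\lambda_0}}.$$
Put $N=e^{\lambda_0T}+\|f_k\|_{\lambda_0}$. The time-independent function $f_k^0$ has $X_k^{\lambda_0}$ norm $O(e^{\lambda_0T})$. Apply Lemma 7 to $f_k-f_k^0$ and absorb the term of size $\eta$. This gives
$$\|f_k\|_{X_k^{\lambda_0}}\lesssim N,\qquad\|G\|_{\lambda_0}\lesssim\eta N.$$
Integrating the inequality of Lemma 8(a), we obtain, for small $\eta$,
$$q(f_k(T))\ge e^{2\lambda_0T}q(f_k^0)+\frac{\lambda_0}4\|f_k\|_{\lambda_0}^2-C\eta^2N^2\ge cN^2.$$

Let $\zeta_1,\dots,\zeta_m$ be the basis functions used to define $P$. Then
$$q(f)\le\langle Pf,f\rangle\lesssim\sum_j|\langle f,\zeta_j\rangle|^2.$$
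If $f=\psi'+k\psi$ and $v=\mathcal J_kf$, then $v_2=-ik\psi$, and so
$$\langle f,\zeta_j\rangle=\int\psi\,(k\zeta_j-\zeta_j')\,dz=\frac ik\int v_2\,(k\zeta_j-\zeta_j')\,dz.$$
The proposition follows if we take the $\varphi$'s to be the functions $\zeta_j$ and $\zeta_j'$. ∎

## 6. Proof of Theorem 1

**Step 1: a wave packet focused at time $T$.** For $k\in J$, put
$$m_j(k)=\int_0^\infty v_2^k(T,z)\varphi_j(z)\,dz.$$
On either type of domain, the $dk$-measure $|J|$ is bounded above and below by positive constants. By the pigeonhole principle, there are an index $j$ and a measurable set $J'\subset J$, with $|J'|\ge|J|/d$, on which $|m_j|=\max_i|m_i|$. Define
$$v^L=2\operatorname{Re}\int_{J'}\frac{e^{ikx}\,v^k(t,z)}{m_j(k)}\,dk.$$
By Proposition 10 and the inequality $\omega_1(k)\le\lambda_0$ on $J$,
$$v^L\in\mathcal V_1,\qquad\|v^L\|_{\mathcal X_1}\lesssim1,\qquad|m_j(k)|^{-1}\lesssim e^{-\lambda_0T}\quad(k\in J').\tag{6.1}$$
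For $|x|\le x_0:=1/(2k_0)$ and $k\in J$ we have $\cos(kx)\ge1/2$. Hence
$$\int_0^\infty v_2^L(T,x,z)\varphi_j(z)\,dz=2\int_{J'}\cos(kx)\,dk\ge|J'|\ge c_1>0.\tag{6.2}$$

**Step 2: the exact solution.** By Proposition 9, the operators $\mathcal J_k\mathcal L_k^{-1}\mathcal J_k^*$ define a bounded operator $\mathcal G$ from real fields in $\mathcal Y_2$ to $\mathcal V_2$. Its values vanish at $t=0$. For $\delta>0$, consider the map
$$w\longmapsto-\mathcal G\,\mathcal N(\delta v^L+w)$$
on the ball $\|w\|_{\mathcal X_2}\le\delta$ of $\mathcal V_2$.

If $\delta$ is small, then $\|\delta v^L+w\|_{\mathcal X_1}\le r_0$ on this ball. By Proposition 6(b), the values of the map have norm at most $C\delta^2$, and its Lipschitz constant is at most $C\delta$. So for every $\delta$ below a fixed constant there is a fixed point $w$, and
$$\|w\|_{\mathcal X_2}\lesssim\delta^2,\qquad w|_{t=0}=0.$$

Put $v=\delta v^L+w$. For almost every $k$, the operator $\mathcal J_k^*$ annihilates the $k$-th mode of
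$$(D-\nu\Delta)v+W'v_2e_1+\mathcal Rv+\mathcal N(v).$$
This field is therefore a gradient, so $v$ solves (4.5). By Proposition 6(c), formula (4.3) defines the solution $u$ of the unforced problem (1.1)–(1.2), and (1.7) holds.

The initial perturbation is
$$v_0(x,y)=2\delta\operatorname{Re}\int_{J'}\frac{e^{ikx}\big(\phi'(y),-ik\phi(y)\big)}{m_j(k)}\,dk.$$
Estimate (1.6) follows from (6.1), the boundedness of $J$, and Bernstein's inequality for $\phi$.

**Step 3: the lower bound.** Recall that $\tilde u_2=v_2+(R+g_1)\xi_x$. By (3.4), Lemma 5 and the bound $\|R\|_\infty\lesssim\eta$,
$$\|\tilde u_2(T)-\delta v_2^L(T)\|_\infty\lesssim\delta^2+\eta\delta.$$
Fix $\delta$ and $\tau_0$ small enough, depending only on $U,M,\mu$. Then (6.2) gives
$$\int_0^\infty\tilde u_2(T,x,z)\varphi_j(z)\,dz\ge\tfrac12c_1\delta\qquad(|x|\le x_0).$$

Let $[z_0,z_1]\subset(0,\infty)$ contain the supports of all the $\varphi_i$. For fixed $x$, change variables by $y=z+\xi(T,x,z)$. We have $dy=h\,dz$ with $1/2\le h\le3/2$, and $z/2\le y\le3z/2$. Therefore
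$$\int_{z_0/2}^{3z_1/2}|u_2(T,x,y)|\,dy\ge\frac{c_1\delta}{4\max_i\|\varphi_i\|_\infty}=:c_0.$$
This is (1.8), with $y_0=z_0/2$ and $y_1=3z_1/2$. ∎

## 7. An explicit profile

Let
$$U(y)=\min\{(y-1)_+,\,2\}.$$
This profile satisfies (1.3) and $U(0)=0$. To see that it is unstable, take $k=1/2$, $s=-ikc$, and
$$\psi=A_1G(\cdot,1)+A_2G(\cdot,3),\qquad G(y,y')=e^{-|y-y'|/2}-e^{-(y+y')/2}.$$
Equation (1.4) holds away from $y=1$ and $y=3$. At these two points it reduces to the jump condition $(U-c)[\psi']=[U']\psi$. The two conditions read
$$c\begin{pmatrix}A_1\\A_2\end{pmatrix}=\begin{pmatrix}1-e^{-1}&e^{-1}-e^{-2}\\-(e^{-1}-e^{-2})&1+e^{-3}\end{pmatrix}\begin{pmatrix}A_1\\A_2\end{pmatrix}.$$
The discriminant of this matrix is $(e^{-1}+e^{-3})^2-4(e^{-1}-e^{-2})^2$. It is negative because $1+e^{-2}<2(1-e^{-1})$. So there is an eigenvalue with $\operatorname{Im}c>0$, and $U$ is Rayleigh unstable.

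Theorem 1 and Corollary 2 therefore apply to this profile for every slip length, including no slip, with the same constants.

## References

[A] S. Alinhac, *Existence d'ondes de raréfaction pour des systèmes quasi-linéaires hyperboliques multidimensionnels*, Comm. Partial Differential Equations 14 (1989).

[B] Y. Brenier, *Homogeneous hydrostatic flows with convex velocity profiles*, Nonlinearity 12 (1999).

[BG] D. Bian and E. Grenier, *Instability of shear layers and Prandtl's boundary layers*, arXiv:2401.15679.

[CKV] P. Constantin, I. Kukavica and V. Vicol, *Contrast between Lagrangian and Eulerian analytic regularity properties of Euler equations*, Ann. Inst. H. Poincaré Anal. Non Linéaire 33 (2016).

[DK] Ju. L. Daleckii and M. G. Krein, *Stability of Solutions of Differential Equations in Banach Space*, American Mathematical Society, 1974.

[G] E. Grenier, *On the nonlinear instability of Euler and Prandtl equations*, Comm. Pure Appl. Math. 53 (2000), 1067–1091.

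[GMM] D. Gérard-Varet, Y. Maekawa and N. Masmoudi, *Gevrey stability of Prandtl expansions for 2-dimensional Navier–Stokes flows*, Duke Math. J. 167 (2018); arXiv:1607.06434.

[GN] E. Grenier and T. T. Nguyen, *$L^\infty$ instability of Prandtl layers*, Ann. PDE 5 (2019), Paper 18; arXiv:1803.11024.

[P] M. Paddick, *Stability and instability of Navier boundary layers*, Differential Integral Equations 27 (2014), 893–930; arXiv:1103.5009.

[QR1] L. Quarisa and J. L. Rodrigo, *Instability of boundary layers with the Navier boundary condition*, J. Math. Fluid Mech. 24 (2022); arXiv:2110.11297.

[QR2] L. Quarisa and J. L. Rodrigo, *Full instability of boundary layers with the Navier boundary condition*, arXiv:2310.14999.

[SC] M. Sammartino and R. E. Caflisch, *Zero viscosity limit for analytic solutions of the Navier–Stokes equation on a half-space, I and II*, Comm. Math. Phys. 192 (1998), 433–461 and 463–491.

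[U] S. Ukai, *A solution formula for the Stokes equation in $\mathbb R^n_+$*, Comm. Pure Appl. Math. 40 (1987).
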